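\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.3em}
\title[Failure of $\bar\partial$-solvability on domains of type four]{Failure of bounded and $L^p$ $\bar\partial$-solvability\\on pseudoconvex domains of type four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\raggedbottom
\begin{abstract}
For every $n\ge6$ we construct a bounded pseudoconvex domain in $\C^n$ with smooth real-analytic boundary, strongly pseudoconvex except at one point of D'Angelo type $4$, on which some H\"older continuous $\db$-closed $(0,1)$-form has no bounded solution. No smaller type is possible. The construction gives type $6$ in $\C^4$ and $\C^5$ and type $10$ in $\C^3$, so it lowers the type $16$ of Du's examples in every dimension. For each $p>2$, solvability in $L^p$ fails on a domain of finite type in $\C^3$. In high dimensions it fails on a domain of type $4$, even for data with any prescribed finite number of derivatives. We also give a domain of finite type in $\C^3$ whose Bergman projection is bounded on $L^p$ only for $p=2$.
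\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\Subset\C^n$ be a pseudoconvex domain with smooth boundary. We say that $L^p$ solvability holds on $\Omega$ if the equation
\begin{equation}\label{eq:dbar}
\db g=f
\end{equation}
has a solution $g\in L^p(\Omega)$ for every $\db$-closed $(0,1)$-form $f$ with coefficients in $L^p(\Omega)$. It always holds for $p=2$~\cite{Hormander}, and it holds for $1\le p\le\infty$ when $\Omega$ is strongly pseudoconvex~\cite{Kerzman}. This paper asks how small a departure from these two cases can destroy it.

Bounded solvability persists under finite type in $\C^2$~\cite{FeffermanKohn,Range} and on convex domains of finite type~\cite{DFF,Cumenge}. Without finite type it can fail, by examples of Sibony~\cite{Sibony} and Berndtsson~\cite{Berndtsson}, and Forn\ae ss--Sibony~\cite{FS} showed that $L^p$ estimates can then fail for $p>2$. Recently Du~\cite{Du} found the first counterexamples of finite type. On the domain
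\begin{equation}\label{eq:Du}
|w|^2+|u^4-v^5|^2+|v|^{16}<1
\end{equation}
in $\C^3$, and on its analogues in every higher dimension, there is a closed form, continuous on the closure, with no bounded solution. These domains have maximal type $16$, and their weakly pseudoconvex points form a set of positive dimension. Finite exponents $p$ are not treated in~\cite{Du}.

Write $\nu$ for the order of vanishing at $t=0$; for a vector it is the smallest order of a component. If $\rho$ defines $\Omega$, the D'Angelo type at $\zeta\in\partial\Omega$ is the supremum of $\nu(\rho\circ\gamma)/\nu(\gamma-\zeta)$ over nonconstant holomorphic germs $\gamma:(\C,0)\to(\C^n,\zeta)$. We say that $\Omega$ has \emph{isolated type $\tau$} if it is a bounded, star-shaped, pseudoconvex domain with smooth real-analytic boundary, has type $\tau$ at the boundary point $\zeta_*\coloneqq(0,\ldots,0,1)$, and is strongly pseudoconvex at all other boundary points.

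For $s\ge0$ and $p<\infty$, $W^{s,p}(\Omega)$ is the Sobolev--Slobodeckij space. We let $W^{s,\infty}(\Omega)$ mean $C^s(\overline\Omega)$, a H\"older space when $s$ is not an integer. Forms are measured through their coefficients, and \eqref{eq:dbar} is understood in distributions.

\begin{theorem}\label{thm:main}
Put $\tau_3=10$, $\tau_4=\tau_5=6$, and $\tau_n=4$ for $n\ge6$. For each $n\ge3$ there is a domain $\Omega_n\subset\C^n$ for which the following hold.
\begin{enumerate}
\item $\Omega_n$ has isolated type $\tau_n$.
\item There are $\varphi_j\in C_c^\infty(\C^n)$, $j\ge1$, such that $\|\db\varphi_j\|_{L^\infty(\Omega_n)}\le1$, while $\|g\|_{L^\infty(\Omega_n)}\ge j$ whenever $\db g=\db\varphi_j$ on $\Omega_n$.
\item There are $s>0$, $p<\infty$, and a $\db$-closed form $f\in C^s_{(0,1)}(\overline\Omega_n)$, smooth on $\overline\Omega_n\setminus\{\zeta_*\}$, such that \eqref{eq:dbar} has no solution in $L^p(\Omega_n\cap O)$ for any open neighborhood $O$ of $\zeta_*$. In particular, it has no bounded solution.
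\end{enumerate}
\end{theorem}

The value $4$ is optimal. At a weakly pseudoconvex point, the slice spanned by the complex normal and a Levi null vector is pseudoconvex in $\C^2$. Its type exceeds $2$ and is even or infinite~\cite{Kohn72}. A pseudoconvex domain of type less than $4$ is therefore strongly pseudoconvex, and bounded solvability holds on it. We do not know whether the values $10$ and $6$ are optimal for $n\le5$.

\begin{theorem}\label{thm:Lp}
Let $2<p\le\infty$ and $0\le s<\infty$. In each of the following cases there are a domain $\Omega\subset\C^n$ of isolated finite type and a $\db$-closed $(0,1)$-form $f$ as described, such that \eqref{eq:dbar} has no solution in $L^p(\Omega)$.
\begin{enumerate}
\item The dimension $n$ is sufficiently large, the type is $4$, and $f\in W^{s,p}(\Omega)$.
\item The dimension is any $n\ge3$ with $s<(n-2)(\frac12-\frac1p)$, and $f\in W^{s,p}(\Omega)$.
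\item The dimension $n$ is sufficiently large, and $f\in C^s(\overline\Omega)$. If $p>4$, the type can be taken to be $4$.
\end{enumerate}
\end{theorem}

Part (ii) with $s=0$ shows that, for every $p>2$, finite type does not imply $L^p$ solvability in $\C^3$. Part (i) becomes false for a smaller type, for $p=2$, and for data in $C^\infty(\overline\Omega)$~\cite{Kohn73}. The domain has to depend on $p$: on a fixed domain of finite type, subellipticity~\cite{Catlin87} and the Sobolev embedding give $L^p$ solvability for $p>2$ close to $2$.

The geometry behind these examples also affects the Bergman projection. Zeytuncu~\cite[Section~3]{Zeytuncu} asked whether, on every smooth bounded pseudoconvex domain, the projection is bounded on $L^p$ for all $p$ near $2$. The answer is negative even under finite type.

\begin{theorem}\label{thm:Bergman}
The domain $D\coloneqq\{|w|^2+|u^3-v^3|^2+|v|^8<1\}\subset\C^3$ is bounded and pseudoconvex, with smooth real-analytic boundary of type at most $8$. For $1<p<\infty$, its Bergman projection is bounded on $L^p(D)$ if and only if $p=2$.
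\end{theorem}

The obstruction we use is that of Du~\cite{Du}, who develops a method of Sibony~\cite{Sibony}: one cuts off a meromorphic function whose restriction to a singular curve has a Taylor coefficient that no holomorphic function can supply. We separate this obstruction from the type. For instance, $\Omega_6$ is given by
\begin{equation}\label{eq:six}
\begin{split}
|w|^2+|z_1^2-\eps z_2|^2+|z_2^2-\eps z_3|^2+|z_3|^4+|z_4^2-\eps z_5|^2&\\
{}+|z_5^2-z_1z_3|^2+|\eps|^{2L}|z|^2&<1,\qquad \eps=c(1-w),
\end{split}
\end{equation}
with $L$ large and $c$ small. At $w=1$ the five quadrics have only the trivial common zero, so the type is $4$. For $w\ne1$, eliminating $z_2,z_3,z_5$ recovers the pair $(u^4-v^5,v^8)$ of \eqref{eq:Du}. The last term makes the points with $w\ne1$ strongly pseudoconvex, but it is too small to affect the scales on which we work.

Letting the coefficients depend on the normal variable is D'Angelo's device for showing that type is not upper semicontinuous~\cite{DAngelo80}. The additional small term is modeled on examples of Catlin and D'Angelo concerning subelliptic exponents; see \cite{Catlin83} and \cite[Section~7]{CatlinDAngelo}. Obstructions placed along a convergent sequence of boundary points occur in the corona counterexamples of infinite type in~\cite{Sibony87,Xing}.

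In Section~\ref{sec:construction} we attach a domain to a polynomial map and estimate a sequence of smooth forms and their solutions. Section~\ref{sec:single} sums these forms and chooses the maps that prove Theorems~\ref{thm:main} and~\ref{thm:Lp}. Appendix~\ref{app:Bergman} proves Theorem~\ref{thm:Bergman}.

\section{Growth of solution norms for smooth forms}\label{sec:construction}

Put $N\coloneqq n-1\ge2$. Let $G=(G_1,\ldots,G_N):\C^N\to\C^N$ be a polynomial map with $G(0)=0$. Let $d_j\ge1$ be the degree of $G_j$, let $G_j^\circ$ be its homogeneous part of degree $d_j$, and put $d\coloneqq\max_jd_j$. We call $G$ \emph{admissible of degree $d$} if $d\ge2$ and the leading forms $G_j^\circ$ have no common zero other than $0$. Define the polynomials
\[
\widetilde G_j(z,\eps)\coloneqq\eps^{d_j}G_j(z/\eps),\qquad\text{so that}\quad \widetilde G_j(z,0)=G_j^\circ(z).
\]
For an integer $L\ge1$ and $0<c\le\frac12$, set $\eps\coloneqq c(1-w)$ and
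\begin{equation}\label{eq:domain}
Q(z,w)\coloneqq|w|^2+|\widetilde G(z,\eps)|^2+|\eps^Lz|^2,\qquad
\Omega\coloneqq\{Q<1\}\subset\C^N\times\C.
\end{equation}

\begin{proposition}\label{prop:geometry}
Let $G$ be admissible of degree $d$. Then $G^{-1}(0)$ is finite. For every $L\ge1$ and all sufficiently small $c$, the domain $\Omega$ has isolated type $2d$.
\end{proposition}
\begin{proof}
By homogeneity, $\max_j|G_j^\circ(z)|/|z|^{d_j}$ has a positive lower bound. Also $|\widetilde G_j(z,\eps)-G_j^\circ(z)|\le C|z|^{d_j-1}$ for $|z|\ge1$ and $|\eps|\le1$. Hence there is $C_0$, depending only on $G$, such that $|\widetilde G(z,\eps)|>1$ whenever $|z|\ge C_0$ and $|\eps|\le1$. Taking $\eps=1$ shows that the algebraic set $G^{-1}(0)$ is compact, hence finite. It also follows that $\{Q\le1\}$ lies in $K\coloneqq\{|z|\le C_0,\ |w|\le1\}$ for every $c$.

As $c\to0$, the function $Q$ tends in $C^1(K)$ to $Q_0\coloneqq|w|^2+|G^\circ(z)|^2$, and
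\[
\left.\frac d{dt}Q_0(tz,tw)\right|_{t=1}\ge2Q_0(z,w).
\]
For small $c$ the corresponding derivative of $Q$ is thus at least $1$ on $\{Q=1\}$. Since $Q(0)=0$, each ray from the origin meets $\{Q=1\}$ exactly once, and transversally. So $\Omega$ is bounded and star-shaped, with smooth real-analytic boundary.

The function $Q$ is plurisubharmonic. It is strictly plurisubharmonic where $w\ne1$, because $(w,\eps^Lz)$ is a local biholomorphism there. The only point of $\overline\Omega$ with $w=1$ is $\zeta_*=(0,1)$.

To find the type at $\zeta_*$, let $\gamma(t)=(z(t),w(t))$ be a nonconstant germ through $\zeta_*$, and put $\ell\coloneqq\nu(\gamma-\zeta_*)$. With $A\coloneqq(w-1,\widetilde G(z,\eps),\eps^Lz)\circ\gamma$, we have
\[
Q\circ\gamma-1=2\operatorname{Re}(w(t)-1)+|A(t)|^2.
\]
The first term has no mixed monomials in $t,\bar t$ and cannot cancel the leading term of $|A|^2$. Therefore
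\begin{equation}\label{eq:order}
\nu(Q\circ\gamma-1)\le2\nu(A).
\end{equation}
If $\nu(w-1)=\ell$, then $\nu(A)\le\ell$. Otherwise $z(t)=\xi t^\ell+O(t^{\ell+1})$ with $\xi\ne0$, and $\eps=O(t^{\ell+1})$. Then $\widetilde G_j=G_j^\circ(\xi)t^{d_j\ell}+O(t^{d_j\ell+1})$, and $G_j^\circ(\xi)\ne0$ for some $j$. In both cases $\nu(A)\le d\ell$, so the type is at most $2d$.

Finally, choose $i$ with $d_i=d$. The $N-1$ forms $G_j^\circ$, $j\ne i$, have a common zero $\xi\ne0$, and $Q(t\xi,1)-1=|G_i^\circ(\xi)|^2|t|^{2d}$. The type is thus exactly $2d$.
\end{proof}

The type is determined by the leading forms of $G$. The obstruction will be determined by its germ at the origin. Let $J\ge1$, $a,b\ge2$, and $m>b$ be integers. We say that $G$ has \emph{signature $(J,a,b,m)$} if there are local holomorphic coordinates $(v,u,y)\in\C\times\C^J\times\C^{N-1-J}$, centered at $0$, such that near $0$
\begin{equation}\label{eq:signature}
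C^{-1}|P|\le|G|\le C(|P|+|v|^m),\qquad P\coloneqq(u_1^a-v^b,\ldots,u_J^a-v^b,y).
\end{equation}
The variables $y$ may be absent. Put $\kappa\coloneqq J(1-1/a)$ and, for $1\le p,q\le\infty$,
\begin{equation}\label{eq:exponents}
\alpha(q)\coloneqq\kappa-\frac2b+\frac{2N+1-2\kappa+2/b}{q},\qquad
\beta(p)\coloneqq\frac{\kappa b-1}{m}+\frac{2N+1+2/m}{p}.
\end{equation}

For the rest of this section, fix an admissible $G$ of degree $d$ with this signature, an integer $L\ge2d$, and $c$ as in Proposition~\ref{prop:geometry}. The integer $k$ is always sufficiently large. Constants implicit in $\lesssim$ and $\asymp$ may depend on all fixed data, including $L$ and $c$, but not on $k$. The scales we need are
\begin{equation}\label{eq:scales}
\delta\coloneqq k^{-1/2},\qquad \sigma\coloneqq\delta^{1/L},\qquad r\coloneqq\delta^{1/b},\qquad R\coloneqq\delta^{1/m}.
\end{equation}
Note that $r/R\to0$ and $\delta/\sigma\to0$.

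Choose a ball $U$ about $0\in\C^N$ so small that the coordinates $(v,u,y)$ are defined and satisfy \eqref{eq:signature} near $\overline U$, and $G$ has no zero in $\overline U\setminus\{0\}$. Choose $w_k$ with $|w_k|=1$ and $|1-w_k|=\sigma$, and set
\[
B_k\coloneqq\{(z,w):|w-w_k|<\sigma/2,\ x\coloneqq z/\eps\in U\}.
\]
On $B_k$ we have $|\eps|\asymp\sigma$, $|z|\lesssim\sigma$, and
\begin{equation}\label{eq:compare}
\sigma^d|G(x)|\lesssim|\widetilde G(z,\eps)|\lesssim\sigma|G(x)|.
\end{equation}
Evaluating $(v,u,y)$ at $x$ gives holomorphic coordinates $(v,u,y,w)$ on $B_k$. Their derivatives of order $\ell$ with respect to $(z,w)$ are $O(\sigma^{-\ell})$, and the volume elements satisfy
\begin{equation}\label{eq:Jacobian}
dV(z,w)\asymp\sigma^{2N}\,dV(v,u,y,w).
\end{equation}

To localize near $w_k$ we use
\[
E_k(w)\coloneqq\Bigl(\frac{1+\bar w_kw}2\Bigr)^k,\qquad
\lambda\coloneqq k\Bigl(\frac{1-|w|^2}2+\frac{|w-w_k|^2}4\Bigr).
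\]
The parallelogram law gives $|1+\bar w_kw|^2/4=1-\lambda/k$. Hence, for $|w|\le1$ and $k\ge2j$,
\begin{equation}\label{eq:peak}
|E_k|=(1-\lambda/k)^{k/2},\qquad |E_k^{(j)}|\le\delta^{-2j}e^{-\lambda/4}.
\end{equation}

Fix $\theta\in C_c^\infty(U\times\{t\in\C:|t|<\frac12\})$ equal to $1$ near the origin, and put $\theta_k\coloneqq\theta(x,(w-w_k)/\sigma)$. Fix $\chi\in C^\infty(\C)$ equal to $0$ on $\{|t|\le1\}$ and to $1$ on $\{|t|\ge2\}$. Define
\begin{equation}\label{eq:Vk}
h\coloneqq\frac{(u_1\cdots u_J)^{a-1}}v,\qquad
V_k\coloneqq\theta_k\,E_k(w)\,\chi(v/r)\,h,\qquad f_k\coloneqq\db V_k.
\end{equation}
Then $V_k\in C_c^\infty(B_k)$, and we extend it by zero to $\C^n$.

\begin{proposition}\label{prop:data}
For $s\ge0$ and $1\le q\le\infty$,
\begin{equation}\label{eq:upper}
\|f_k\|_{W^{s,q}(\Omega)}\lesssim\sigma^{-(s+1+3dN)}\,\delta^{\alpha(q)-2s}.
\end{equation}
\end{proposition}
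\begin{proof}
On a smoothly bounded domain, $\|f\|_{W^{\ell+t,q}}\lesssim\|f\|_{W^{\ell,q}}^{1-t}\|f\|_{W^{\ell+1,q}}^t$ for integers $\ell\ge0$ and $0<t<1$. The exponents in \eqref{eq:upper} are affine in $s$, so we may assume that $s$ is an integer. Write $f_k=f_k'+f_k''$, where
\[
f_k'\coloneqq\theta_kE_k\,(u_1\cdots u_J)^{a-1}\,\frac{\chi_{\bar t}(v/r)}{rv}\,d\bar v,\qquad
f_k''\coloneqq E_k\,\chi(v/r)\,h\,\db\theta_k.
\]
On $\Omega\cap B_k$, the inequality $Q<1$, together with \eqref{eq:signature} and \eqref{eq:compare}, gives
\begin{equation}\label{eq:Pbound}
|P|\lesssim|G(x)|\lesssim\sigma^{-d}(1-|w|^2)^{1/2}\lesssim\sigma^{-d}\delta\lambda^{1/2}.
\end{equation}

At a point of $\Omega$ in the support of $\db\theta_k$, either $|w-w_k|\gtrsim\sigma$ or $|G(x)|\gtrsim1$. In both cases $\lambda\gtrsim k\sigma^{2d}\ge k^{1/2}$, by \eqref{eq:Pbound} and $L\ge2d$. The derivatives of the factors other than $E_k$ grow at most like powers of $k$. By \eqref{eq:peak}, each derivative of $f_k''$ therefore tends to zero on $\Omega$ faster than every power of $\delta$.

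For an integer $i\ge1$, let $S_i$ be the part of $\Omega\cap\operatorname{supp}f_k'$ where $i-1\le\lambda<i$, and put $\Lambda_i\coloneqq i\sigma^{-d}\delta\ge\delta$. On $S_i$ we have $r\le|v|\le2r$, so $|v|^b\lesssim\delta$. By \eqref{eq:Pbound},
\[
|u_j|\lesssim\Lambda_i^{1/a},\qquad |y|\lesssim\Lambda_i.
\]
Here and below the constants are independent of $i$. The variable $w$ satisfies $0<1-|w|^2\le2i\delta^2$ and $|w-w_k|\le2i^{1/2}\delta$, so it ranges over a set of area $O(i^{3/2}\delta^3)$. Since $J/a+(N-1-J)=N-1-\kappa$, we obtain from \eqref{eq:Jacobian} that
\begin{equation}\label{eq:volume}
\operatorname{vol}(S_i)\lesssim i^{3/2}\delta^3r^2\Lambda_i^{2(N-1-\kappa)}.
\end{equation}

On $S_i$, the four scalar factors of $f_k'$ are bounded by constant multiples of $1$, $e^{-i/4}$, $\Lambda_i^\kappa$, and $r^{-2}$. Each differentiation in $(v,u,y,w)$ multiplies these bounds by at most a constant times $\sigma^{-1}$, $\delta^{-2}$, $\Lambda_i^{-1/a}$, and $r^{-1}$, respectively. All four numbers are at most $\delta^{-2}$. Returning to $(z,w)$ costs $\sigma^{-1}$ for each derivative and one more $\sigma^{-1}$ for $d\bar v$. Thus, for $\ell\le s$,
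\begin{equation}\label{eq:pointwise}
\sup_{S_i}|\nabla^\ell f_k'|\lesssim\sigma^{-s-1}\delta^{-2s}e^{-i/4}\Lambda_i^\kappa r^{-2}.
\end{equation}
Multiply \eqref{eq:pointwise} by the $1/q$ power of \eqref{eq:volume} and sum over $i$. The factor $e^{-i/4}$ absorbs all powers of $i$. The resulting power of $\delta$ is $\alpha(q)-2s$, and that of $\sigma^{-1}$ is $s+1+d\kappa+2d(N-1-\kappa)/q\le s+1+3dN$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $1\le p\le\infty$. Every $g\in L^p(\Omega\cap B_k)$ with $\db g=f_k$ on $\Omega\cap B_k$ satisfies
\begin{equation}\label{eq:lower}
\|g\|_{L^p(\Omega\cap B_k)}\gtrsim\sigma^{2N}\delta^{\beta(p)}.
\end{equation}
\end{proposition}
\begin{proof}
Set
\[
\begin{aligned}
W_k&\coloneqq\{w:\delta^2\le1-|w|^2\le2\delta^2,\ |w-w_k|\le\delta\},\\
K_k&\coloneqq\{(v,u,y,w):|v|\le R,\ |P|\le\delta,\ w\in W_k\}.
\end{aligned}
\]
The set $W_k$ has area comparable to $\delta^3$. On it $\lambda\le5/4$, so $|E_k|\gtrsim1$ by \eqref{eq:peak}. On $K_k$, both $(v,u,y)$ and $(w-w_k)/\sigma$ tend uniformly to $0$. Hence $K_k$ is a subset of $B_k$, and $\theta_k=1$ near it. Since $R^m=\delta$, \eqref{eq:signature} gives $|G(x)|\lesssim\delta$ on $K_k$. Therefore $|\widetilde G(z,\eps)|\lesssim\sigma\delta$ there, and also $|\eps^Lz|\lesssim\sigma^{L+1}=\sigma\delta$. It follows that
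\[
Q\le1-\delta^2+O(\sigma^2\delta^2)<1\quad\text{on }K_k,
\]
so $K_k\subset\Omega\cap B_k$.

After modifying $g$ on a null set, we have $g=V_k+H$ with $H$ holomorphic on $\Omega\cap B_k$. Since $R/2>2r$, the function $g$ equals $E_kh+H$ and is holomorphic near $K_k\cap\{|v|\ge R/2\}$.

For each $J$-tuple $\omega$ of $a$th roots of unity, consider the curve
\[
\gamma_\omega(t)\coloneqq(t^a,\omega_1t^b,\ldots,\omega_Jt^b,0)
\]
in the coordinates $(v,u,y)$. It lies in $\{P=0\}$, so $(\gamma_\omega(t),w)\in K_k$ for $|t|^a\le R$ and $w\in W_k$. Fix such a $w$. For a function $F$, put
\[
F^\sharp(t)\coloneqq a^{-J}\sum_\omega\omega_1\cdots\omega_J\,F(\gamma_\omega(t),w).
\]
Then $h^\sharp(t)=t^M$ with $M\coloneqq Jb(a-1)-a$. A monomial in $(v,u,y)$ has zero average unless the exponent of every $u_j$ is congruent to $a-1$ modulo $a$. Consequently $H^\sharp$, which is holomorphic near the disc $|t|^a\le R$, vanishes at $0$ to order at least $Jb(a-1)>M$. For $R/2\le T^a\le R$, $T>0$, this gives
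\begin{equation}\label{eq:moment}
\frac1{2\pi}\int_0^{2\pi}g^\sharp(Te^{i\phi})e^{-iM\phi}\,d\phi=E_k(w)T^M.
\end{equation}
The right-hand side has modulus comparable to $R^{M/a}=R^{\kappa b-1}$. As $g$ is continuous, \eqref{eq:lower} follows for $p=\infty$.

For $p<\infty$, let $\mathcal I(v,w)$ be the integral of $|g|^p$ with respect to $(u,y)$ over the slice $\{|P(v,u,y)|\le\delta\}$. Because $P$ is Lipschitz near $0$, this slice contains a ball of radius comparable to $\delta$ about each zero of $P(v,\cdot,\cdot)$. The submean inequality yields
\[
|g(\gamma_\omega(t),w)|^p\lesssim\delta^{-2(N-1)}\mathcal I(t^a,w)\qquad(R/2\le|t|^a\le R).
\]
By \eqref{eq:moment} and Jensen's inequality,
\[
\int_0^{2\pi}\mathcal I(\varrho e^{i\phi},w)\,d\phi\gtrsim\delta^{2(N-1)}R^{(\kappa b-1)p}\qquad(R/2\le\varrho\le R,\ w\in W_k).
\]
Integrate against $\varrho\,d\varrho$ and over $W_k$, and apply \eqref{eq:Jacobian}. The result is
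\[
\int_{\Omega\cap B_k}|g|^p\,dV\gtrsim\sigma^{2N}\delta^{2N+1}R^{(\kappa b-1)p+2}=\sigma^{2N}\delta^{p\beta(p)},
\]
which implies \eqref{eq:lower}.
\end{proof}

\section{Nonexistence of bounded and \texorpdfstring{$L^p$}{Lp} solutions}\label{sec:single}

The powers of $\sigma$ in \eqref{eq:upper} and \eqref{eq:lower} do not depend on $L$. Since $\sigma=\delta^{1/L}$, any gap between the powers of $\delta$ absorbs them once $L$ is large.

\begin{proposition}\label{prop:criterion}
Let $G$ be admissible of degree $d$ with signature $(J,a,b,m)$. Suppose that $1\le p,q\le\infty$ and
\begin{equation}\label{eq:criterion}
0\le2s<\alpha(q)-\beta(p).
\end{equation}
For $L$ sufficiently large and then $c$ sufficiently small, the domain \eqref{eq:domain} has isolated type $2d$, and the following hold.
\begin{enumerate}
\item There are $\varphi_j\in C_c^\infty(\C^n)$ such that $\|\db\varphi_j\|_{W^{s,q}(\Omega)}\to0$, while the infimum of $\|g\|_{L^p(\Omega)}$ over the solutions of $\db g=\db\varphi_j$ tends to infinity.
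\item There is a $\db$-closed $(0,1)$-form $f\in W^{s,q}(\Omega)$, smooth on $\overline\Omega\setminus\{\zeta_*\}$, such that \eqref{eq:dbar} has no solution in $L^p(\Omega\cap O)$ for any open neighborhood $O$ of $\zeta_*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\alpha(q)-2s=A+2\mu$ and $\beta(p)=A-2\mu$, where $\mu>0$. Take $L\ge2d$ with $L\mu\ge s+1+3dN$, and take $c$ as in Proposition~\ref{prop:geometry}. Then the right-hand side of \eqref{eq:upper} is at most $\delta^{A+\mu}$, and that of \eqref{eq:lower} is at least $\delta^{A-\mu}$.

Let $k_j\coloneqq4^{2Lj}$ for $j\ge j_0$, with $j_0$ large. The corresponding scales are $\delta_j=4^{-Lj}$ and $\sigma_j=4^{-j}$. Put $\varphi_j\coloneqq\delta_j^{-A}V_{k_j}$. Propositions~\ref{prop:data} and~\ref{prop:lower} give
\begin{equation}\label{eq:gap}
\|\db\varphi_j\|_{W^{s,q}(\Omega)}\lesssim\delta_j^{\mu},\qquad
\|g\|_{L^p(\Omega\cap B_{k_j})}\gtrsim\delta_j^{-\mu}
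\end{equation}
whenever $\db g=\db\varphi_j$ on $\Omega\cap B_{k_j}$. This proves (i).

On $B_{k_j}$ we have $\sigma_j/2<|1-w|<3\sigma_j/2$ and $|z|\lesssim\sigma_j$. These sets are thus pairwise disjoint and shrink to $\zeta_*$. The series
\[
f\coloneqq\sum_{j\ge j_0}\db\varphi_j
\]
is locally finite on $\C^n\setminus\{\zeta_*\}$, so its sum is smooth and $\db$-closed there. It converges in $W^{s,q}(\Omega)$ by \eqref{eq:gap}. Suppose that $g\in L^p(\Omega\cap O)$ solves $\db g=f$. For large $j$, the set $B_{k_j}$ lies in $O$, and $f=\db\varphi_j$ on it. Then \eqref{eq:gap} gives $\|g\|_{L^p(\Omega\cap O)}\gtrsim\delta_j^{-\mu}\to\infty$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to find an admissible map on $\C^{n-1}$ of degree $\tau_n/2$ whose signature satisfies $\alpha(\infty)>\beta(\infty)$. Indeed, \eqref{eq:criterion} then holds with $q=\infty$, small $s>0$, and large finite $p$. Since $\|g\|_{L^p(\Omega)}\lesssim\|g\|_{L^\infty(\Omega)}$, Proposition~\ref{prop:criterion} gives all three assertions, after passing to a subsequence for (ii).

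Replacing $G(x)$ by $(G(x),x_{N+1})$ adds one variable to $y$. This preserves admissibility, the degree, the signature, and the numbers $\alpha(\infty)$ and $\beta(\infty)$. We therefore need only treat $n=6,4,3$, and we shall obtain the following values:
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c|c}
n&d&(J,a,b,m)&\alpha(\infty)&\beta(\infty)&\alpha(\infty)-\beta(\infty)\\\hline
6&2&(1,4,5,8)&7/20&11/32&1/160\\
4&3&(1,3,5,9)&4/15&7/27&1/135\\
3&5&(1,2,7,12)&3/14&5/24&1/168
\end{array}
\]

\emph{The case $n=6$.} Take
\[
G(x)\coloneqq(x_1^2-x_2,\ x_2^2-x_3,\ x_3^2,\ x_4^2-x_5,\ x_5^2-x_1x_3),
\]
which gives the domain \eqref{eq:six}. The leading forms $x_1^2$, $x_2^2$, $x_3^2$, $x_4^2$, $x_5^2-x_1x_3$ vanish simultaneously only at $0$. Use the coordinates $v=x_1$, $u=x_4$, $y=(G_1,G_2,G_4)$. Near $0$ we have $x_3=v^4+O(|y|)$ and $x_5=u^2+O(|y|)$. Thus $G_3=v^8+O(|y|)$ and $G_5=u^4-v^5+O(|y|)$, which gives \eqref{eq:signature}.

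\emph{The case $n=4$.} Take
\[
G(x)\coloneqq(x_1^3-x_2,\ x_2^3,\ x_3^3-x_1^2x_2).
\]
The leading forms are $x_1^3$, $x_2^3$, $x_3^3-x_1^2x_2$, so $G$ is admissible. In the coordinates $v=x_1$, $u=x_3$, $y=G_1$, we have $G_2=v^9+O(|y|)$ and $G_3=u^3-v^5+O(|y|)$. Again \eqref{eq:signature} follows.

\emph{The case $n=3$.} Let $(X,Y)$ be the linear coordinates of $\C^2$, put $Z\coloneqq Y-X^2$, and take
\[
G_1\coloneqq Z^2-XY^2Z-XY^3-Y^5,\qquad G_2\coloneqq XZ^2-Y^4.
\]
These are quintics in $(X,Y)$ with leading forms $X^3Y^2-Y^5$ and $X^5$, so $G$ is admissible. Expanding and using $X^2+Z=Y$, one checks the identity
\begin{equation}\label{eq:identity}
G_2=(X-Y^2)G_1-Y^4(XZ+Y^3).
\end{equation}

Now use $(X,Z)$ as coordinates, and give them the weights $2$ and $7$. Since $Y=X^2+Z$, the polynomial $G_1$ equals $Z^2-X^7$ plus monomials of weight at least $17$. By the implicit function theorem, the equation $\partial G_1/\partial Z=0$ has a solution $Z=\psi(X)=O(X^5)$ near $0$, and $G_1(X,\psi(X))=-X^7(1+O(X))$. Taylor expansion in $Z$ about $\psi(X)$ gives
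\[
G_1=(Z-\psi(X))^2\,U_1(X,Z)-X^7U_2(X),\qquad U_1(0)=U_2(0)=1,
\]
with $U_1,U_2$ holomorphic. In the local coordinates $u\coloneqq(Z-\psi)U_1^{1/2}$ and $v\coloneqq XU_2^{1/7}$, we have $G_1=u^2-v^7=P$.

Put $\varrho\coloneqq\max\{|v|^{1/2},|u|^{1/7}\}$. Near $0$ we have $|X|\lesssim\varrho^2$, $|Z|\lesssim\varrho^7$, $|Y|\lesssim\varrho^4$, and $\varrho^{14}\le|P|+|v|^7$. By \eqref{eq:identity},
\[
|G_2|\lesssim|P|+\varrho^{25}\lesssim|P|+|P|^{25/14}+|v|^{25/2}\lesssim|P|+|v|^{12}.
\]
This proves \eqref{eq:signature} with signature $(1,2,7,12)$.
\end{proof}

In the case $n=6$, one may replace $x_1x_3$ by $tx_1x_3$ for any $t>0$ and rescale $u$, without changing $L$. As $t,c\to0$, the polynomial $Q$ tends to $|w|^2+\sum_{j=1}^5|z_j|^4$, which defines a convex domain of finite type. Bounded solvability holds on that domain~\cite{DFF}, and so it is destroyed by arbitrarily small polynomial perturbations of fixed degree that keep the domain pseudoconvex and of type at most $4$.

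\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
From \eqref{eq:exponents} and $m>b\ge2$ we obtain
\begin{align}
\alpha(p)-\beta(p)&\ge\kappa\Bigl(1-\frac bm-\frac2p\Bigr)-\frac2b,\label{eq:pp}\\
\alpha(\infty)-\beta(p)&\ge\kappa\Bigl(1-\frac bm\Bigr)-\frac2b-\frac{2N+2}p.\label{eq:infp}
\end{align}
In each case we verify \eqref{eq:criterion} and apply Proposition~\ref{prop:criterion}(ii).

(i) For $I,J\ge1$, consider the map
\begin{equation}\label{eq:chain}
G\coloneqq(x_0^2-x_1,\ \ldots,\ x_{I-1}^2-x_I,\ x_I^2,\ u_1^2-x_0^2,\ \ldots,\ u_J^2-x_0^2)
\end{equation}
in the $N=I+J+1$ variables $x_0,\ldots,x_I,u_1,\ldots,u_J$. It is admissible of degree $2$. Put $v=x_0$, and let $y$ consist of the first $I$ components of $G$. Then $x_I^2=v^{m}+O(|y|)$ with $m=2^{I+1}$, so $G$ has signature $(J,2,2,2^{I+1})$. The right-hand side of \eqref{eq:pp} is
\[
\frac J2\Bigl(1-2^{-I}-\frac2p\Bigr)-1.
\]
Since $p>2$, we can fix $I$ so that the bracket is positive. The expression then exceeds $2s$ for all large $J$.

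(ii) Take $J=n-2$ and
\begin{equation}\label{eq:lines}
G\coloneqq(v^{b^2},\ u_1^b-v^b,\ \ldots,\ u_J^b-v^b).
\end{equation}
This map is admissible of degree $b^2$ and has signature $(J,b,b,b^2)$. As $b\to\infty$, the right-hand side of \eqref{eq:pp} tends to $(n-2)(1-2/p)$, which exceeds $2s$.

(iii) For the map \eqref{eq:lines} with $b$ fixed, the right-hand side of \eqref{eq:infp} is affine in $J$ with slope $(1-1/b)^2-2/p$. This slope is positive for large $b$, and \eqref{eq:criterion} then holds with $q=\infty$ for all large $J$. For the map \eqref{eq:chain} with $I$ fixed, the slope is $(1-2^{-I})/2-2/p$, which is positive for large $I$ when $p>4$.
\end{proof}

\appendix
\section{Unboundedness of the Bergman projection}\label{app:Bergman}

We test the projection on a single monomial, as is customary on Reinhardt domains; see~\cite{Zeytuncu}. The domain $D$ is not Reinhardt, but it has enough symmetry to isolate $vw^k$.

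\begin{proof}[Proof of Theorem~\ref{thm:Bergman}]
Put $S\coloneqq|u^3-v^3|^2+|v|^8$. The function $|w|^2+S$ is proper and plurisubharmonic, and its derivative along the Euler field is at least $2$ where it equals $1$. So $D$ is bounded, star-shaped, and pseudoconvex, with smooth real-analytic boundary.

Let $\gamma$ be a nonconstant germ through $(u_0,v_0,w_0)\in\partial D$, and put $\ell\coloneqq\nu(\gamma-\gamma(0))$. Let $A\coloneqq F\circ\gamma-F(\gamma(0))$, where $F\coloneqq(u^3-v^3,v^4,w)$. By the argument for \eqref{eq:order}, the type is at most $8$ once we show that $\nu(A)\le4\ell$. This is clear if $w-w_0$ or $v-v_0$ has order $\ell$. Otherwise $\nu(u^3-u_0^3)\le3\ell$, so either the first component of $A$ or $v^3-v_0^3$ has order at most $3\ell$. In the latter case $v_0\ne0$, since $\nu(v-v_0)>\ell$, and then $\nu(v^4-v_0^4)\le3\ell$ as well.

Let $\mathbf B$ be the Bergman projection, and put $h_k\coloneqq vw^k$. The compact group of unitary maps
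\[
\Gamma(u,v,w)=(\omega e^{i\theta}u,e^{i\theta}v,e^{i\phi}w),\qquad\omega^3=1,
\]
preserves $D$. Let $\Pi g$ be the average of $e^{-i\theta-ik\phi}\,g\circ\Gamma$ over this group. The operator $\Pi$ is a contraction on each $L^p(D)$, is self-adjoint on $L^2(D)$, and fixes $h_k$. It annihilates every other monomial, so it maps holomorphic functions to multiples of $h_k$. Hence $\Pi\mathbf Bg=\langle g,h_k\rangle h_k/\|h_k\|_2^2$. With $1/p+1/p'=1$, it follows that
\begin{equation}\label{eq:rankone}
\|\mathbf B\|_{L^p\to L^p}\ge\frac{\|h_k\|_p\|h_k\|_{p'}}{\|h_k\|_2^2}.
\end{equation}
The right-hand side is symmetric in $p$ and $p'$, so it suffices to show that it is unbounded when $p>2$.

Integration in $w$ gives, for $1<q<\infty$,
\[
\|h_k\|_q^q=\frac{2\pi}{kq+2}\int_{S<1}|v|^q(1-S)^{kq/2+1}\,dV(u,v).
\]
Put $r\coloneqq k^{-1/6}$ and $R\coloneqq k^{-1/8}$. For $\varrho\in\{r,R\}$, the set
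\[
\{\varrho/2\le|v|\le\varrho,\ |u-v|\le k^{-1/2}\varrho^{-2}\}
\]
has volume comparable to $k^{-1}\varrho^{-2}$. On it $|u|\le2\varrho$, so $|u^3-v^3|\le7k^{-1/2}$ and $S\le50/k$. Therefore, for large $k$,
\begin{equation}\label{eq:hlower}
\|h_k\|_q^q\gtrsim k^{-2}\varrho^{q-2}.
\end{equation}

For an upper bound when $q=2$, we use $(1-S)^{k+1}\le e^{-k|u^3-v^3|^2}$. The substitution $\xi=k^{1/2}u^3$ gives
\[
\begin{aligned}
\int_\C e^{-k|u^3-v^3|^2}\,dV(u)&=\frac{k^{-1/3}}3\int_\C e^{-|\xi-k^{1/2}v^3|^2}|\xi|^{-4/3}\,dV(\xi)\\
&\lesssim k^{-1/3}(1+k^{1/2}|v|^3)^{-4/3}\asymp k^{-1}(r+|v|)^{-4}.
\end{aligned}
\]
Consequently
\[
\|h_k\|_2^2\lesssim k^{-2}\int_{|v|<1}\frac{|v|^2\,dV(v)}{(r+|v|)^4}\lesssim k^{-2}\log k.
\]
Apply \eqref{eq:hlower} with $(q,\varrho)=(p,R)$ and with $(q,\varrho)=(p',r)$. The right-hand side of \eqref{eq:rankone} is then at least a constant multiple of
\[
\frac{(R/r)^{1-2/p}}{\log k}=\frac{k^{(1-2/p)/24}}{\log k},
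\]
which tends to infinity.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Berndtsson} Bo Berndtsson, \emph{A smooth pseudoconvex domain in $\C^2$ for which $L^\infty$-estimates for $\bar\partial$ do not hold}, Ark. Mat. \textbf{31} (1993), 209--218.
\bibitem{Catlin83} David Catlin, \emph{Necessary conditions for subellipticity of the $\bar\partial$-Neumann problem}, Ann. of Math. (2) \textbf{117} (1983), 147--171.
\bibitem{Catlin87} David Catlin, \emph{Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains}, Ann. of Math. (2) \textbf{126} (1987), 131--191.
\bibitem{CatlinDAngelo} David W. Catlin and John P. D'Angelo, \emph{Subelliptic estimates}, arXiv:0906.0009 (2009).
\bibitem{Cumenge} Anne Cumenge, \emph{Sharp estimates for $\bar\partial$ on convex domains of finite type}, Ark. Mat. \textbf{39} (2001), 1--25.
\bibitem{DAngelo80} John P. D'Angelo, \emph{Subelliptic estimates and failure of semicontinuity for orders of contact}, Duke Math. J. \textbf{47} (1980), 955--957.
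\bibitem{DFF} Klas Diederich, Bert Fischer, and John Erik Forn\ae ss, \emph{H\"older estimates on convex domains of finite type}, Math. Z. \textbf{232} (1999), 43--61.
\bibitem{Du} Yun-Heng Du, \emph{Failure of bounded $\bar\partial$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127 (2026).
\bibitem{FeffermanKohn} Charles L. Fefferman and Joseph J. Kohn, \emph{H\"older estimates on domains of complex dimension two and on three-dimensional CR manifolds}, Adv. in Math. \textbf{69} (1988), 223--303.
\bibitem{FS} John Erik Forn\ae ss and Nessim Sibony, \emph{Smooth pseudoconvex domains in $\C^2$ for which the corona theorem and $L^p$ estimates for $\bar\partial$ fail}, Complex Analysis and Geometry, Plenum Press, New York, 1993, pp.~209--222.
\bibitem{Hormander} Lars H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. \textbf{113} (1965), 89--152.
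\bibitem{Kerzman} Norberto Kerzman, \emph{H\"older and $L^p$ estimates for solutions of $\bar\partial u=f$ in strongly pseudoconvex domains}, Comm. Pure Appl. Math. \textbf{24} (1971), 301--379.
\bibitem{Kohn72} Joseph J. Kohn, \emph{Boundary behavior of $\bar\partial$ on weakly pseudo-convex manifolds of dimension two}, J. Differential Geom. \textbf{6} (1972), 523--542.
\bibitem{Kohn73} Joseph J. Kohn, \emph{Global regularity for $\bar\partial$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.
\bibitem{Range} R. Michael Range, \emph{Integral kernels and H\"older estimates for $\bar\partial$ on pseudoconvex domains of finite type in $\C^2$}, Math. Ann. \textbf{288} (1990), 63--74.
\bibitem{Sibony} Nessim Sibony, \emph{Un exemple de domaine pseudoconvexe r\'egulier o\`u l'\'equation $\bar\partial u=f$ n'admet pas de solution born\'ee pour $f$ born\'ee}, Invent. Math. \textbf{62} (1980), 235--242.
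\bibitem{Sibony87} Nessim Sibony, \emph{Probl\`eme de la couronne pour des domaines pseudoconvexes \`a bord lisse}, Ann. of Math. (2) \textbf{126} (1987), 675--682.
\bibitem{Xing} Xu Xing, \emph{The $H^p$-Corona theorem on bounded pseudoconvex domains with $C^2$ boundary}, arXiv:2611.30323 (2026).
\bibitem{Zeytuncu} Yunus E. Zeytuncu, \emph{A survey of the $L^p$ regularity of the Bergman projection}, arXiv:2005.08311 (2020).
\end{thebibliography}
\end{document}
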